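\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ev}{\operatorname{ev}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
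\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Rational curves on Fano varieties over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex Fano variety. Batyrev's heuristic for Manin's Conjecture assumes that the Lang--Weil estimate holds for $\mathrm{Mor}(\mathbb{P}^1,X)$ uniformly in the degree. We prove this for almost all reductions of $X$, along every rational ray in the interior of the nef cone of curves that does not come from accumulating covers. Nothing is assumed about the Picard rank, accumulating subvarieties, or the components of $\mathrm{Mor}(\mathbb{P}^1,X)$. If there is one such ray, then for each fixed large $q$ the $\mathbb{F}_q(t)$-points are Zariski dense, and their number grows at least linearly in every open subset.
\end{abstract}

\maketitle

\section{Introduction}

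Let $X$ be a smooth Fano variety of dimension $n$ over $\F_q$. Its points over $\F_q(t)$ are the $\F_q$-points of $\Mor(\PP^1,X)$. Batyrev's heuristic \cite{Bat88} derives the growth rate in Manin's Conjecture from three assumptions. After exceptional curves are discarded, the components of $\Mor(\PP^1,X)$ should have the expected dimension, there should be boundedly many in each class, and a component $M$ should have roughly $q^{\dim M}$ points.

Over $\C$, Lehmann, Riedl and Tanimoto \cite{LRT23} explain the failures of the first assumption by maps $Y \to X$ that do not decrease the Fujita invariant. The third assumption is the one that turns such geometry into arithmetic. The Lang--Weil estimate justifies it only when $q$ is large in terms of the degree. For fixed $q$ it produces no curve of large degree, so it does not even show that $X(\F_q(t))$ is Zariski dense.

Estimates for fixed $q$ are known for special varieties. These include varieties with large group actions, hypersurfaces of low degree by the circle method (\cite{BV17}, \cite{BS20}), and quartic del Pezzo surfaces \cite{DLTT25} by the homological strategy of Ellenberg and Venkatesh \cite{EV05}. See \cite{LT26} for a survey. The goal of this paper is to prove such an estimate from a birational condition on $X$ alone.

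\subsection{Accumulating classes}

Geometric Manin's Conjecture \cite{LT19} predicts that exceptional dominant families of curves come from covers of $X$ whose ramification the curves can avoid. We use the following numerical form of this condition.

\begin{definition}
Let $X$ be a smooth complex Fano variety. A class $\alpha$ in the interior of the nef cone of curves $\Nef_1(X)$ is \emph{accumulating} if for every $\delta>0$ there are a smooth projective variety $X'$, a dominant generically finite morphism $\pi: X' \to X$ of degree at least $2$, and a class $\gamma \in \Nef_1(X')$ such that
\[
\Vert \pi_*\gamma-\alpha\Vert<\delta \qquad \text{and} \qquad K_{X'/X}\cdot\gamma<\delta.
\]
The other interior classes are \emph{non-accumulating}. They form an open cone.
\end{definition}

If no cover of degree at least $2$ has the same Fujita invariant as $X$, then every interior class is non-accumulating (Example \ref{ex:gap}). The definition puts no condition on the subvarieties of $X$, and it allows accumulating covers in directions other than $\alpha$.

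\subsection{Main results}

We write $\deg\beta=-K_X\cdot\beta$ and assume $n \geq 2$.

\begin{theorem}\label{thm:count}
Let $X$ be a smooth complex Fano variety of dimension $n$ and let $\alpha$ be a rational non-accumulating class. There are a positive multiple $z$ of $\alpha$, a divisor $Y \subset X$, a model of $(X,Y)$ over a finitely generated subring $A \subset \C$, an integer $N\geq 1$, and constants $k_1,q_0,C$ with the following property.

Let $A \to \F_q$ be a homomorphism with $q \geq q_0$. Let $R_k$ be the set of $\F_q$-morphisms $\PP^1 \to X_{\F_q}$ of class $kz$ whose image is not contained in $Y_{\F_q}$. Then for every $k \geq k_1$
\[
\left| \frac{\# R_k}{q^{k\deg z+n}} - N \right| \leq \frac{C}{\sqrt q}.
\]
\end{theorem}

The point is that $q_0$ and $C$ are independent of $k$. Classes on a reduction are specified by their degrees against a fixed basis of divisors on $X$.

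\begin{theorem}\label{thm:dense}
Let $X$ be a smooth complex Fano variety that has a non-accumulating class. We can choose $A$ and $q_0$ so that for every $A \to \F_q$ with $q \geq q_0$ the set $X_{\F_q}(\F_q(t))$ is Zariski dense. Moreover, for every non-empty open subset $U$ of $X_{\F_q(t)}$ and all large $B$, the number of rational points of $U$ of anticanonical height at most $B$ is at least a positive constant times $B$.
\end{theorem}

Suppose $X$ has a model over a finitely generated ring $A_0 \subset \C$. We may take $A \supset A_0$, and then every closed point of a dense open subset of $\Spec A_0$ lifts to $\Spec A$. Thus almost every reduction of $X$ satisfies potential density and Manin's linear growth conjecture over $\F_q(t)$.

\begin{corollary}\label{cor:hyp}
Fix $d \leq n-1$. For every large prime $p$, a general hypersurface of degree $d$ in $\PP^{n+1}$ over $\overline{\F}_p$ satisfies the conclusions of Theorem \ref{thm:dense} over some finite field of definition.
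\end{corollary}

\begin{remark}
We do not prove Manin's Conjecture itself. We treat only constant varieties, and we determine the leading constant only up to $O(q^{-1/2})$. The hypothesis also excludes some Fano varieties, such as those of Picard rank $1$ covered by anticanonical conics (Example \ref{ex:conics}).
\end{remark}

The proof has three steps. The first, over $\C$, is a form of Movable Bend-and-Break (see \cite{BLRT22} for threefolds) in which a prescribed curve of class $z$ breaks off while an arbitrary jet stays fixed (Theorem \ref{thm:break}). An integrality argument modelled on Chebyshev's estimates shows that every large family degenerates to a multiple cover. We deform this cover by solving a Riemann--Hilbert problem of the kind used in Poletsky's theory of discs \cite{Pol91}.

The second step needs Theorem \ref{thm:break} in finitely many classes only, so it applies in large characteristic. We degenerate a curve of class $kz$ to linearly many pieces of bounded degree. Each piece contributes one degree of vanishing to the cohomology of the space of curves relative to the boundary where a curve of class $z$ has broken off (Theorem \ref{thm:vanish}). As in \cite{JLR26}, the pieces we retain pass through general points, which keeps them out of accumulating subvarieties. The local analysis adapts Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dri02}.

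In the third step the trace formula gives an approximate recursion for $\#R_k$. Since point counts are non-negative, we can solve it without computing any stable cohomology.

\section{Background}

We fix $X$ and $\alpha$ as in Theorem \ref{thm:count}, and work over $\C$ until Section \ref{sec:vanish}. A class $\beta$ is \emph{$\delta$-close} if $\Vert \beta/\deg\beta-\alpha/\deg\alpha\Vert<\delta$. A map $f:\PP^1 \to X$ is \emph{$m$-free} if every summand of $f^*T_X$ has degree at least $m$. A \emph{map with bubbles} is a genus $0$ stable map to $\PP^1\times X$ of degree one over $\PP^1$. It consists of a main component $\PP^1$ and bubbles attached to it.

\begin{theorem}[{\cite[Section 1.1]{JLR26}}]\label{thm:JLR}
Every rational ray in the interior of $\Nef_1(X)$ contains the class of a very free rational curve.
\end{theorem}

We need only the following consequence of Beraldo's stabilization theorem.

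\begin{theorem}[{\cite[Theorem 1.3.1 and Corollary 1.3.6]{Ber26}}]\label{thm:Ber}
Let $x\in X$ be very general, and let $\Mor_{x,y}$ be the space of maps with $0\mapsto x$ and $\infty\mapsto y$. There is a very free $\gamma\in\Mor_{x,x}$ with the following properties.
\begin{enumerate}
\item For all large $j$ and every $y\in X$, the space $\Mor_{x,y}$ contains a very free map of class $j[\gamma]\in H_2(X,\mathbb Z)$.
\item Two elements of $\Mor_{x,y}$ with the same class in $H_2(X,\mathbb Z)$ lie in the same connected component after enough copies of $\gamma$ are glued on at $0$ and smoothed.
\end{enumerate}
\end{theorem}

\subsection{Quasi-maps}

Suppose $X \subset \PP^{N_0}$ is embedded by $H$, with affine cone $\widehat X$. A \emph{quasi-map} of degree $d$ is a non-zero $F\in H^0(\PP^1,\OO(d))^{N_0+1}$ with values in $\widehat X$. It has a base divisor $B$ and an underlying map $h:\PP^1\to X$, and $(h,B)$ determines $F$ up to a scalar.

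If $F$ is a limit of morphisms, then by stable reduction each base point $p$ carries a connected union of rational curves through $h(p)$ whose $H$-degree is $\operatorname{mult}_pB$. Rational curves of anticanonical degree $1$ are not free, so they lie in a proper closed subset of $X$. This gives the following principle.
\begin{equation}\label{eq:moving}
\parbox{0.85\textwidth}{If $h$ does not map into this closed subset, a base point carrying anticanonical degree $1$ has only finitely many possible positions.}
\end{equation}

\subsection{A family of bubbles}

\begin{lemma}\label{lem:Z}
There are a positive multiple $z$ of $\alpha$ and an open subset $Z\subset\Mor(\PP^1,X)$, stable under $\operatorname{Aut}(\PP^1,\infty)$, with the following properties. Its members are very free, birational onto their images and of class $z$. The map $\ev_\infty:Z\to X$ is smooth, and every fiber $Z_y$ is non-empty and connected.
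\end{lemma}

\begin{proof}
Fix $x,\gamma,j$ as in Theorem \ref{thm:Ber}. Let $\mathcal A$ be the space of very free maps of class $j[\gamma]$ with $0\mapsto x$. It is smooth and surjective over $X$ by $\ev_\infty$. To $a\in\mathcal A$ attach a chain of $j'-j$ copies of $\gamma$ at $0$, and mark $\infty$. For each $y$, once $j'$ is large, the curves obtained from $\mathcal A_y$ lie in a single connected family of trees of free curves from $x$ to $y$. This property is constructible in $y$ and persists as $j'$ grows, so all large $j'$ work for every $y$.

Choose a multiple $\alpha'$ of $\alpha$ with $\alpha'-[\gamma]$ in the interior of $\Nef_1(X)$. For sufficiently divisible $j'$, Theorem \ref{thm:JLR} lets us attach at $x$ a further very free curve of class $j'(\alpha'-[\gamma])$. The total class is $z=j'\alpha'$.

On the stack of one-pointed trees of free curves the evaluation map is smooth, and we have singled out one component of each fiber. Their union is constructible. It is also open, because $\mathcal A\to X$ is a submersion and a path in one fiber can be moved to nearby fibers. In each component the irreducible very free curves are dense. The multiple covers among them have smaller dimension, since a very free curve has degree at least $3$. We let $Z$ consist of the remaining curves.
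\end{proof}

We fix $Z$ from now on. A \emph{$Z$-bubble} is a member of $Z$ attached by its point $\infty$.

\section{Grauert--M\"ulich}

Fix a very ample multiple $H$ of $-K_X$. For a pseudo-effective divisor $\Theta$ put $\Vert\Theta\Vert=\Theta\cdot H^{n-1}$. If $\Theta$ is effective, this number bounds its multiplicity at every point. Since $\alpha$ is an interior class, there is $c>0$ such that
\begin{equation}\label{eq:interior}
\Theta\cdot\beta\geq c\Vert\Theta\Vert\deg\beta\qquad\text{whenever $\beta$ is $c$-close}.
\end{equation}
The next lemma is a variant of the Grauert--M\"ulich theorem of \cite[Section 3]{LRT23}. It is the only place where we use that $\alpha$ is non-accumulating.

\begin{lemma}\label{lem:GM}
There are $\epsilon,\delta_0>0$ with the following property. Let $S\subset\Mor(\PP^1,X)$ be an irreducible dominant family of maps of a $\delta_0$-close class $\beta$. Suppose $\deg\beta\geq n/\delta_0$ and $\dim S\geq(1-\delta_0)\deg\beta$. Then:
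\begin{enumerate}
\item the general fiber of $\ev:S\times\PP^1\to X$ is irreducible;
\item the general member of $S$ is $\epsilon\deg\beta$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=\deg\beta+n-\dim S\leq2\delta_0\deg\beta$. Suppose $\ev$ factors rationally through a generically finite map $X'\to X$ with $X'$ smooth and projective. The lifted curves form a dominant family of some nef class $\gamma$, so $\dim S\leq-K_{X'}\cdot\gamma+n$. Thus
\begin{equation}\label{eq:ram}
K_{X'/X}\cdot\gamma\leq\nu.
\end{equation}
For small $\delta_0$ this forces $X'\to X$ to be birational, which proves (1).

For (2) we may assume that $S$ is $\mathrm{PGL}_2$-stable and smooth, and that its members are free of constant splitting type. Suppose the claim fails for $f\in S$. For small $\epsilon$ and $\delta_0$ the splitting type then has a gap. That is, there is a Harder--Narasimhan subbundle $0\neq E'\subsetneq f^*T_X$ whose summands exceed those of the quotient $E''$ by at least $\nu+2$, and
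\begin{equation}\label{eq:small}
\deg E''\leq n\bigl(\epsilon\deg\beta+n(\nu+2)\bigr).
\end{equation}
Let $E_0$ be the kernel of $T_fS\otimes\OO\to f^*T_X$. Since $T_fS$ has codimension $\nu$ in $H^0(f^*T_X)$, we have $h^1(E_0)\leq\nu$. So the summands of $E_0$ have degree at least $-\nu-1$, and the derivative $E_0\to\mathcal Hom(E',E'')$ of the subspaces $E'_t\subset T_{f(t)}X$ vanishes. The fibers of $E_0$ and the $\mathrm{PGL}_2$-orbits span the tangent spaces to the general fiber of $\ev$. By (1), $E'$ therefore comes generically from a saturated subsheaf of $T_X$.

Let $\mathcal E$ be the corresponding quotient of $T_X$, of rank $s$, and put $\Theta=c_1(\mathcal E)$. This class is positive on very free curves. By Theorem \ref{thm:JLR} it is pseudo-effective and non-zero, so $\Vert\Theta\Vert\geq1$. Write the image of $\bigwedge^sT_X\to\det\mathcal E$ as $\mathfrak a\cdot\det\mathcal E$. The ideal $\mathfrak a$ is cosupported in codimension at least $2$. It contains the ideal of a divisor in $|\Theta+aH|$, where $a$ depends only on $X$.

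The log canonical threshold of a divisor is at least the inverse of its largest multiplicity. So on a log resolution $X'$ of $\mathfrak a$, an exceptional divisor $E$ of discrepancy $a_E\geq1$ satisfies $\operatorname{ord}_E\mathfrak a\leq C\Vert\Theta\Vert a_E$, with $C$ depending only on $X$. By \eqref{eq:interior} and \eqref{eq:ram},
\[
\deg E''=\Theta\cdot\beta-\operatorname{colength}(f^{-1}\mathfrak a)\geq\Vert\Theta\Vert(c\deg\beta-C\nu).
\]
This contradicts \eqref{eq:small} when $\epsilon$ and $\delta_0$ are small.
\end{proof}

\section{Breaking curves with a fixed jet}

Let $m\geq1$ and let $\sigma$ be a map from the divisor $m\infty\subset\PP^1$ to $X$. We denote by $U_\sigma(\beta)$ the space of $m$-free maps of class $\beta$ that extend $\sigma$. It is smooth of dimension $\deg\beta+n-nm$, and its components are dominant families.

\begin{theorem}\label{thm:break}
There are $\delta>0$ and $D_0$ with the following property. Suppose $\beta$ is $\delta$-close, $D=\deg\beta\geq D_0$ and $1\leq m\leq D^{2/3}$. For every $\sigma$, the closure of each connected component $T$ of $U_\sigma(\beta)$ contains a member of $U_\sigma(\beta-z)$ with one $Z$-bubble attached at a point other than $\infty$.
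\end{theorem}

In this section $d=H\cdot\beta$, and $\Gm$ acts by rescaling the coordinate $t$ of $\PP^1$. Let $Q$ be the scheme of quasi-maps of degree $d$. Let $\overline T\subset Q$ be the closure of the set of $F$ that represent maps in $\Gm\cdot T$.

\subsection{Symmetric limits}

\begin{lemma}\label{lem:volume}
Let $\Gm$ act on an affine space with positive weights, each occurring at most $N_1$ times. Let $V$ be an invariant closed subvariety of dimension $w$, and let $w(k)$ be the dimension of its $\mu_k$-fixed locus. Then
\[
\prod_{\ell\ \mathrm{prime}}\ \prod_{a\geq1}\ell^{w(\ell^a)}\geq\frac{w!}{N_1^w\deg V}.
\]
\end{lemma}

\begin{proof}
The weighted Hilbert series of $V$ is asymptotic to $v/(1-t)^w$ at $t=1$, for a positive rational number $v$. Pass to an initial ideal for a term order refining the usual degree. This writes $v$ as a sum of $\deg V$ terms, each the inverse of the product of the weights of $w$ distinct coordinates. Hence $v\leq N_1^w\deg V/w!$.

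Fix a prime $\ell$, and let $L$ be the prime-to-$\ell$ part of the least common multiple of the weights. The forms of weight $\ell^aL$ have as base locus the fixed locus of $\mu_{\ell^{a+1}}$. Choose successively, for $a=0,1,\ldots$, a collection of $w(\ell^a)-w(\ell^{a+1})$ general forms of weight $\ell^aL$. After step $a$ the common zero locus in $V$ has dimension at most $w(\ell^{a+1})$, so we obtain a system of parameters. Now $v$ is an integer divided by the product of their weights. Its $\ell$-adic valuation is therefore at least $-\sum_{a\geq1}w(\ell^a)$. Thus $v$ times the product in the statement is a positive integer.
\end{proof}

\begin{lemma}\label{lem:symmetric}
Given a small $\delta>0$ and a large $A_1$, there is $A_2$ such that the following holds for large $D$, with $\beta,m,\sigma,T$ as in Theorem \ref{thm:break}. There is a quasi-map $G(t^\ell)\in\overline T$ with $G(0)\neq0$ and $A_1\leq D/\ell\leq A_2$. The map $f$ underlying $G$ satisfies $\deg f\geq(1-2\delta)D/\ell$, has $O(\delta)$-close class, and is $\epsilon\deg f$-free.
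\end{lemma}

\begin{proof}
Let $k_0$ be a countable algebraically closed field of definition of $X$. Choose $x\in\ev_0(T)$ generic over $k_0$, so that every rational curve through $x$ is free, and choose a lift $\hat x\in\widehat X$. View a component $T_x$ of the fiber of $T$ over $x$ as a set of polynomials $\hat x+F_1t+\dots+F_dt^d$. Let $V$ be the closure of $\Gm\cdot T_x$. Then $\dim V\geq D-nm$.

The closure of $T_x$ is a component of a scheme defined by equations of bounded degree in $O(D)$ variables, so its degree is at most $C^D$. Sweeping out by $\Gm$ multiplies the degree by at most a polynomial in $D$. Since $m\leq D^{2/3}$, Lemma \ref{lem:volume} gives
\begin{equation}\label{eq:cheb}
\sum_{\ell,a}w(\ell^a)\log\ell\geq D\log D-O(D).
\end{equation}

A $\mu_k$-fixed point of $V$ has the form $G(t^k)$. If the map $f$ underlying $G$ has degree $e_f$, then $f$ moves with $f(0)=x$ in dimension $e_f$. By \eqref{eq:moving}, the base points of $G$ add at most $(D/k-e_f)/2$ parameters. In particular $w(k)\leq D/k$.

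The terms of \eqref{eq:cheb} with $a\geq2$ thus contribute $O(D)$. Recall that $\sum_{\ell\leq y}\log\ell/\ell=\log y+O(1)$. If $w(\ell)<(1-\delta)D/\ell$ for all primes between $D/A_2$ and $D/A_1$, the left side of \eqref{eq:cheb} is at most $D\log D-\delta D\log(A_2/A_1)+O(D)$. For large $A_2$ this is impossible.

So for some prime $\ell$ in this range the fixed locus has a component of dimension at least $(1-\delta)D/\ell$. By the count above, its maps $f$ have degree at least $(1-2\delta)D/\ell$ and form a family of at least that dimension. The class $\beta-\ell[f]$ is effective of degree at most $2\delta D$, so $[f]$ is $O(\delta)$-close. The smallest closed $k_0$-subvariety of $\Mor(\PP^1,X)$ containing this family is dominant. Lemma \ref{lem:GM} applies to it. As the $\epsilon\deg f$-free locus is open and defined over $k_0$, the general $f$ in our family lies in it.
\end{proof}

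\subsection{Moving quasi-maps}

Choose homogeneous polynomial vector fields $\xi_a$, all of degree $e+1\geq2$, that are tangent to $\widehat X$ and span its tangent space at each non-zero point.

Let $h:\PP^1\to X$ be a map and let $\Sigma\geq m\infty$ be an effective divisor with $h^*T_X(-\Sigma)$ nef. Let $\cP_m(h,\Sigma)$ be the space of pairs $(\iota,h')$ as follows.
\begin{itemize}
\item The map $\iota:\Sigma\hookrightarrow\PP^1$ is an embedding that equals the inclusion on $m\infty$.
\item The map $h'$ has the class of $h$, and has either no bubble or one $Z$-bubble attached outside $\iota(\Sigma)$.
\item We have $h'\circ\iota=h|_\Sigma$, and $h'^*T_X(-\iota(\Sigma))$ is nef on the main component.
\end{itemize}
These maps are unobstructed, so $\cP_m(h,\Sigma)$ is smooth and the maps with a bubble form a divisor. We call $(h,\Sigma)$ \emph{$m$-breakable} if the connected component of $h$ meets this divisor.

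\begin{lemma}\label{lem:move}
Suppose $(h,B)\in\overline T$, $\Sigma\geq(e+1)B+(m+1)\infty$, and $h^*T_X(-\Sigma)$ is nef.
\begin{enumerate}
\item If $(\iota,h')$ has no bubble and lies in the component of $h$ in $\cP_m(h,\Sigma)$, then $(h',\iota(B))\in\overline T$.
\item If $(h,\Sigma)$ is $m$-breakable, then the conclusion of Theorem \ref{thm:break} holds for $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Q\times\PP^1$ let $\cS'\subset\OO(d)^{N_0+1}$ be the subsheaf generated locally by the universal quasi-map $F$ and by the products of the $\xi_a(F)$ with an equation of $m\infty$. Let $\cS$ be generated in addition by the derivative of $F$ along local vector fields on $\PP^1$ that vanish on $m\infty$. We write $\cS'_F\subset\cS_F$ for their images in $\OO(d)^{N_0+1}$ on a fiber. For $F=(h,B)$ there is an exact sequence
\[
0\to\OO\to\cS'_F\to h^*T_X(-eB-m\infty)\to0,
\]
and $\cS_F/\cS'_F$ has finite length. So both sheaves have $H^1=0$ under our assumptions.

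Away from $\infty$ and the base points, $\cS$ is a subbundle. Its restriction to the fiber therefore differs from $\cS_F$ by a sheaf of finite length, and the first direct image of $\cS$ on $Q$ vanishes near $F$. The kernel of $\cS\to\cS_F$ is an extension of a sheaf of finite length by a quotient of a sum of copies of $\cS$. So its first direct image vanishes too, and every section of $\cS_F$ extends to a section of $\cS$ over a neighborhood of $F$. The same holds for $\cS'$.

Such a section satisfies the linearized equations of $Q$, so it is a vector field on $Q$. Its flow preserves the restriction to $m\infty$ of a quasi-map without base points. It is therefore tangent to $\overline T$.

(1) Join $h$ to $(\iota,h')$ by a smooth path without bubbles, and let $F_\tau$ be the resulting path of quasi-maps. Near a point of $\Sigma$ with multiplicity $M$ in $\Sigma$ and $k$ in $B$ we can write
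\[
F_\tau=(\text{unit})\cdot s_\tau^k\bigl(\hat h(s_\tau)+O(s_\tau^M)\bigr).
\]
Here $s_\tau$ is a local coordinate and $\hat h$ is a fixed local lift of $h$. Differentiating shows that $\partial_\tau F_\tau\in H^0(\cS_{F_\tau})$. The same formula shows that the colength of $\cS_{F_\tau}$ in its saturation is constant, so $h^0(\cS_{F_\tau})$ is constant. Locally in $\tau$, the velocity is thus a combination, with continuous coefficients, of vector fields tangent to $\overline T$. The equations of $\overline T$ evaluated at $F_\tau$ satisfy a linear differential equation, so they vanish for all $\tau$.

(2) Take a map with a bubble in the component of $h$, attached at $p$. Let $\mathcal C\to\A^1_\varepsilon$ be the blow-up of $\PP^1\times\A^1$ at $(p,0)$. Let $\widetilde Q$ be the scheme of quasi-maps on the fibers of $\mathcal C$ that have total degree $d$ and degree $H\cdot z$ on the exceptional curve. Our map, with base divisor $\iota(B)$, gives $F_0\in\widetilde Q$. By (1), $F_0$ is a limit of points with $\varepsilon\neq0$ representing maps in $\Gm\cdot T$.

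Define $\cS'$ on this family as before. Since the bubble is free, its first direct image again vanishes near $F_0$. Consider the first-order deformations of the universal quasi-map in the direction $\partial_\varepsilon$ that, near $\infty$ and the base points, differ from the trivial deformation by a section of $\cS'$. They exist locally on the curve, because $F_0$ maps the bubble to the smooth locus of $\widehat X$, and they form a torsor under $\cS'$. So there is a global one. This is a vector field on $\widetilde Q$ lifting $\partial_\varepsilon$.

Away from the bubble this field is a combination of $F$ and the $\xi_a(F)$. Its flow therefore creates no base points, and it preserves the jet at $m\infty$. Start at a map in $\Gm\cdot T$ close to $F_0$ and flow to $\varepsilon=0$. We arrive at a map with a $Z$-bubble. All maps along the way are $m$-free on the main component, since the sections of $\cS'_{F_0}$ extend and generate at a general point. Rescaling by $\Gm$ completes the proof.
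\end{proof}

\subsection{Breaking multiple covers}

Fix a small $\delta_1>0$. A map $f$ and an effective divisor $\Sigma$ form an \emph{admissible pair} if $[f]$ is $\delta_1$-close, $f$ is $\epsilon\deg f$-free, $\Sigma$ contains $\infty$ but not $0$, and $\deg(\Sigma+\infty)\leq\delta_1\deg f$. We write $\Sigma_\ell$ for the pullback of $\Sigma$ under $t\mapsto t^\ell$.

Let $S^+$ be the space of maps $g$ of class $[f]$ that agree with $f$ on $\Sigma$ and have $g^*T_X(-\Sigma-\infty)$ nef. Let $S$ be the component containing $f$ of the locus in $S^+$ where $g$ agrees with $f$ on $\Sigma+\infty$.

\begin{lemma}\label{lem:ev}
If $\delta_1$ is small and $(f,\Sigma)$ is admissible, then $\ev:S\times(\PP^1\setminus\Sigma)\to X$ is smooth, has connected general fibers, and is surjective outside codimension $2$.
\end{lemma}

\begin{proof}
Smoothness follows from nefness, and connectedness from Lemma \ref{lem:GM}. Suppose the image misses a prime divisor $\Theta$. Then a general $g\in S$ meets $\Theta$ only at points of $\Sigma$. At a point of multiplicity $M$ in $\Sigma+\infty$ we have $g=f+s^M(v+O(s))$ in local coordinates, with $v$ general. Expanding an equation of $\Theta$ in powers of $g-f$ shows that the local intersection number is at most $M\Vert\Theta\Vert$. Thus $\Theta\cdot[f]\leq\delta_1\Vert\Theta\Vert\deg f$, contrary to \eqref{eq:interior}.
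\end{proof}

\begin{proposition}\label{prop:RH}
If $(f,\Sigma)$ is admissible, then $(f(t^\ell),\Sigma_\ell)$ is $2$-breakable for all large $\ell$.
\end{proposition}

\begin{proof}
The map $f(t^\ell)$ is nearly constant inside the unit disc. We will deform this disc until it sweeps out a member of $Z$, while the $\ell$ sheets follow its boundary.

\textbf{Step 1: the boundary.} Choose a general $\zeta\in Z$. It lies in the image of $\ev$ and has $\zeta(0)\in\ev_0(S)$. Except at finitely many points of $\C$, it maps into an open set over which $\ev$ is a topological fiber bundle with connected fibers. Moving $f$ in $S$, we may assume $f(0)=\zeta(0)$.

Lift $\zeta$ through $\ev$ on small discs around $0$ and the exceptional points, with value $(f,0)$ at $0$. Join the discs by arcs to form a tree, and extend the lift along the arcs using the connectedness of the fibers. By homotopy lifting it extends to $\C$ compactified by a circle at infinity. We get continuous functions $g_\rho(t)\in S$ and $w_\rho(t)\in\PP^1\setminus\Sigma$, for $\rho\in[0,\infty]$ and $|t|=1$, with
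\begin{equation}\label{eq:lift}
\ev(g_\rho(t),w_\rho(t))=\zeta(\rho t),\qquad(g_0,w_0)=(f,0).
\end{equation}

\textbf{Step 2: holomorphic data.} Let $M$ be the multiplicity of $\infty$ in $\Sigma$. In a chart of $X$ at $f(\infty)$ write
\[
g(s)=f(s)+\mu(g)s^{-M}+O(s^{-M-1})\qquad(g\in S^+).
\]
For $w\notin\Sigma$ the map $g\mapsto(g(w),\mu(g))$ is a submersion. By Jouanolou's trick we may replace $S^+$, and $S$ with it, by an affine-space bundle whose total space is affine. Then both are holomorphic neighborhood retracts in an affine space. The differential of the submersion has a holomorphic right inverse over the Stein manifold $S\times(\PP^1\setminus\Sigma)$. The inverse function theorem now gives a holomorphic map $\Phi(g,w,y,\mu)\in S^+$, defined for $g\in S$ and $(y,\mu)$ near $(g(w),0)$, such that
\[
\Phi(g,w,y,\mu)(w)=y,\qquad\mu(\Phi(g,w,y,\mu))=\mu,\qquad\Phi(g,w,g(w),0)=g.
\]

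Approximate $g_\rho$ and $w_\rho$ uniformly by Laurent polynomials in $t$ of bounded degree, continuously in $\rho$ and without change at $\rho=0$. Retract $g_\rho$ to $S$, and then replace it by $\Phi(g_\rho,w_\rho,\zeta(\rho t),0)$. Now $w_\rho$ is a Laurent polynomial, $g_\rho$ is holomorphic, and \eqref{eq:lift} holds on a fixed annulus $e^{-3\eta}<|t|<e^{3\eta}$.

Let $\zeta_\lambda$ be a chart of $Z$ centered at $\zeta$. The evaluation map of $\zeta^*T_X$ splits over $\PP^1\setminus\{\infty\}$ and over $\PP^1\setminus\{0\}$. Interpolate between the two splittings as $\rho$ goes from $0$ to $\infty$, and apply the inverse function theorem. We get $\Psi_\rho(t,\lambda,y)$, defined for $t$ in the annulus and $(\lambda,y)$ near $(0,\zeta(\rho t))$, with
\[
\zeta_{\Psi_\rho(t,\lambda,y)}(\rho t)=y,\qquad\Psi_\rho(t,\lambda,\zeta_\lambda(\rho t))=\lambda.
\]
It is continuous in $\rho$, holomorphic in the other variables, and independent of $t$ when $\rho=0$.

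\textbf{Step 3: gluing.} Put $\varphi=t^\ell+w_\rho(t)$. We seek a map $h_\rho$ of the form
\begin{align*}
h^{\mathrm{in}}(t)&=\zeta_{\lambda^+(t)}(\rho t)&&\text{for }|t|<e^{-\eta},\\
h^{\mathrm{mid}}(t)&=\Phi\bigl(g_\rho(t),w_\rho(t),\zeta_{\lambda^-(t)}(\rho t),\mu^+(t)\bigr)(\varphi(t))&&\text{for }e^{-2\eta}<|t|<e^{2\eta},\\
h^{\mathrm{out}}(t)&=f(\varphi(t))+\mu^-(t)\varphi(t)^{-M}&&\text{for }|t|>e^{\eta}.
\end{align*}
Here $\lambda^+,\lambda^-,\mu^+,\mu^-$ are small bounded holomorphic functions on the discs $|t|<e^{-\eta}$, $|t|>e^{-2\eta}$, $|t|<e^{2\eta}$, $|t|>e^\eta$ of $\PP^1$ respectively. The pieces agree on the two overlaps if
\begin{align*}
\lambda^+-\lambda^-&=E_1:=\Psi_\rho(t,\lambda^-,h^{\mathrm{mid}})-\lambda^-,\\
\mu^--\mu^+&=E_2:=\varphi^M\bigl(h^{\mathrm{mid}}-f(\varphi)\bigr)-\mu^+.
\end{align*}
On the inner overlap $\varphi-w_\rho=O(e^{-\eta\ell})$, and on the outer one $1/\varphi=O(e^{-\eta\ell})$. So $E_1$ and $E_2$ are holomorphic functions of $(\lambda^-,\mu^+)$ on a fixed ball for the supremum norm, of size $O(e^{-\eta\ell})$. By Cauchy's estimates their derivatives are equally small on a smaller ball.

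The projections $P_{<0}$ and $P_{\geq0}$ onto the two parts of a Laurent series are bounded operators on the bounded holomorphic functions on an annulus. For large $\ell$ and a small constant $\nu$, the contraction principle solves
\[
\lambda^-=\nu-P_{<0}E_1,\qquad\mu^+=-P_{\geq0}E_2,
\]
continuously in $\rho$ and holomorphically in $\nu$. With $\lambda^+=\nu+P_{\geq0}E_1$ and $\mu^-=P_{<0}E_2$, the pieces agree.

\textbf{Step 4: conclusion.} Take $\nu=0$. For $\rho=0$ the solution is $\lambda^-=\mu^+=0$, so $h_0=f(t^\ell)$. As $\rho\to\infty$ the maps $h_\rho$ converge to $h_\infty$ with the $Z$-bubble $\zeta_{\lambda^+(0)}$ attached at $0$.

Since $w_\rho$ avoids $\Sigma$, for large $\ell$ each finite point of $\Sigma$ has $\ell$ simple preimages under $\varphi$ near the unit circle, moving continuously with $\rho$. At $\infty$ we have $\varphi^{1/\ell}=t(1+O(1/t))$. This defines embeddings $\iota_\rho$ of $\Sigma_\ell$ with $\varphi\circ\iota_\rho=t^\ell$. Every member of $S^+$ agrees with $f$ on $\Sigma$, so $h_\rho\circ\iota_\rho=h_0|_{\Sigma_\ell}$. The same holds for all small $\nu$. Differentiating in $\nu$ gives sections of $h_\rho^*T_X(-\iota_\rho(\Sigma_\ell))$. They span the fibers on the inner overlap, because $\partial\lambda^+/\partial\nu$ is close to the identity. So this bundle is nef, and we have a path in $\cP_2(h_0,\Sigma_\ell)$.
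\end{proof}

\begin{corollary}\label{cor:uniform}
For every $A_2$ there is $L$ with the following property. If $(f,\Sigma)$ is admissible with $\deg f\leq A_2$, and $\ell\geq mL$ is divisible by $L$, then $(f(t^\ell),\Sigma_\ell)$ is $m$-breakable.
\end{corollary}

\begin{proof}
These admissible pairs form a scheme of finite type over $\C$. For each $\ell_0$, the pairs for which $(f(t^{\ell_0}),\Sigma_{\ell_0})$ is $2$-breakable form a constructible subset. These countably many subsets cover the scheme, so finitely many do. Let $L$ be a common multiple of the corresponding $\ell_0$.

Given a pair, choose a path in $\cP_2(f(t^{\ell_0}),\Sigma_{\ell_0})$ that ends with a bubble. Translations act on this space, so we may assume that neither $\iota(\Sigma_{\ell_0})$ nor the node ever meets $0$. Pull the path back by $t\mapsto t^{\ell/\ell_0}$. The embeddings lift, and are trivial on $m\infty$ since $\ell/\ell_0\geq m$. The new path ends at a map with $\ell/\ell_0$ $Z$-bubbles. This map is unobstructed relative to the divisor, so we can smooth all of its nodes but one.
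\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:break}]
Take $G$, $f$ and $\ell$ from Lemma \ref{lem:symmetric}. The base divisor of $G(t^\ell)$ has degree at most $2\delta d$. Let $\Sigma$ be $e+1$ times the base divisor of $G$ on $\A^1$, plus $\lceil3(e+1)\delta d/\ell\rceil\infty$. For small $\delta$ and large $A_1$ the pair $(f,\Sigma)$ is admissible. Choose $L$ as in Corollary \ref{cor:uniform}, and a multiple $\ell'$ of $L$ with $m\leq\ell-\ell'<m+L$. As $D\to\infty$ we have $\ell'/\ell\to1$ and $m/\ell\to0$. So for large $D$, the divisors $\Sigma_\ell$ and $\Sigma_{\ell'}$ satisfy the inequality of Lemma \ref{lem:move} for the degree $d$ quasi-maps $G(t^\ell)$ and $G(t^{\ell'})$.

Let $a$ go from $0$ to $\infty$, avoiding the finitely many values for which $t^\ell+at^{\ell'}$ has a finite critical value in $\Sigma$. The maps $f(t^\ell+at^{\ell'})$ give a path in $\cP_m(f(t^\ell),\Sigma_\ell)$. By Lemma \ref{lem:move}(1) we have $G(t^\ell+at^{\ell'})\in\overline T$. Rescaling $t$ and passing to the limit gives $G(t^{\ell'})\in\overline T$. Now apply Corollary \ref{cor:uniform} and Lemma \ref{lem:move}(2).
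\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

\subsection{Spreading out}

From now on $\rho$ is the Picard rank of $X$. Choose very ample divisors $H_1,\ldots,H_\rho$ forming a basis of $N^1(X)_{\mathbb Q}$, such that $-K_X$ is a positive combination of them. Let $\widehat X$ now be the corresponding multicone. A quasi-map is a tuple $F=(F^1,\ldots,F^\rho)$ with values in $\widehat X$, with base divisors $B^i$ and underlying map $h$.

Present $T_X$ as the cokernel of a matrix of forms $\OO(-e''H_1)^{\oplus}\to\OO(-e'H_1)^{\oplus}$. Evaluating the matrix on $F^1$ and taking the cokernel defines a sheaf $\mathcal T_F$. On $\PP^1$ its torsion-free quotient is $h^*T_X(-e'B^1)$. The vanishing of $H^1$ of a twist of $\mathcal T_F$ is an open condition in families.

Let $\kappa$ be a large integer and put
\[
\beta=\kappa z,\qquad\kappa_i=H_i\cdot\beta,\qquad b=\lceil\kappa^{1/2}\rceil,\qquad m=\lceil\kappa^{5/9}\rceil,\qquad m'=\lceil\kappa^{3/5}\rceil.
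\]
In this section all constants depend only on an initial model of $X$, $Z$ and the $H_i$, and not on $\kappa$. Put $k_1=\kappa(2\deg\beta+16)$ and $D_k=k\deg z+n$. We will choose a hypersurface section $Y\subset X$ below.

A \emph{tooth} is a quasi-map of multidegree $(\kappa_i)$ that has no base point at $\infty$ and sends $\infty$ outside $Y$. It is \emph{good} if
\[
\operatorname{mult}_0B^i\leq b,\qquad\deg B^i\leq2b\qquad\text{for all }i,
\]
and all summands of $h^*T_X(-e'B^1)$ have degree at least $m'$. This is an open condition.

Let $o=(o^i)$ with $0\leq o^i\leq b$, and let $\sigma$ be a jet of length $m$ at $0$. Let $\cQ(o,\sigma)$ be the space of maps with $Z$-bubbles attached outside $\{0,\infty\}$ that have jet $\sigma$, and that become good teeth when a base point of order $o$ is inserted at $0$.

\begin{construction}\label{cons:spread}
We choose $Y$, and a finitely generated ring $A\ni1/2$ over which all the data are defined, so that every geometric fiber satisfies the following.
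\begin{enumerate}
\item[(a)] The family $Z$ has the properties in Lemma \ref{lem:Z}, and $Y$ is a divisor.
\item[(b)] Every map of degree at most $k_1\deg z$ with image not in $Y$ is free. Those of class $k_1z$ form $N\geq1$ components, each defined over $A$.
\item[(c)] Consider the maps $h$ with image not in $Y$ and $0\leq\kappa_i-H_i\cdot h\leq b$ that are not $(m'+e'b)$-free. They form a locus of dimension at most $(1-\delta_0)\deg\beta$.
\item[(d)] Every connected component of every $\cQ(o,\sigma)$ contains a map with a bubble.
\end{enumerate}
Only finitely many classes are involved and the conditions are constructible, so it suffices to arrange them over $\C$. For (b) and (c), take $Y$ to contain the images of the non-dominant families that violate them, and use Lemma \ref{lem:GM}. For (d), apply Theorem \ref{thm:break} with $0$ and $\infty$ exchanged, and deform the resulting map to a general one with the same jet and one bubble. By Lemma \ref{lem:GM} its main component is $\epsilon\deg\beta/2$-free. So for large $\kappa$ it defines a good tooth.
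\end{construction}

\subsection{Degeneration to a union of teeth}

We work on a geometric fiber, over a field $\Bbbk$, with $\ell$-adic coefficients $\Lambda$. Fix $k$ and put $r=\lceil k/\kappa\rceil$. Choose distinct $p_1,\ldots,p_r\in\A^1$.

Let $M_k^+$ be the space of maps of class $kz$ with $f(p_j)\notin Y$ for all $j$, and let $M_k\subset M_k^+$ be the free locus. Let $\overline M_k$ be the space of maps obtained by attaching $a\geq0$ $Z$-bubbles to a member of $M_{k-a}$, at distinct points of $\A^1\setminus\{p_j\}$. It is smooth of dimension $D_k$. The complement of $\jmath:M_k\hookrightarrow\overline M_k$ is a normal crossings divisor.

\begin{theorem}\label{thm:vanish}
If $\kappa$ is large and $r\geq\deg\beta$, then:
\begin{enumerate}
\item the maps of class $kz$ with image not in $Y$ that are not $r$-free form a locus of dimension less than $D_k-r$;
\item $H^i(\overline M_k,\jmath_!\Lambda)=0$ for $i<r/2$.
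\end{enumerate}
\end{theorem}

Put $t_j=u/(t-p_j)$. Since $(p_j-p_l)t_jt_l=u(t_j-t_l)$, the ring $\Bbbk[u,t_1,\ldots,t_r]$ is free over $\Bbbk[u]$ with basis $1$ and the powers $t_j^a$. It defines a family of curves whose fiber is $\PP^1\setminus\{p_j\}$ for $u\neq0$, and is the union of the $r$ coordinate axes for $u=0$.

Let $W$ be the space of pairs $(u,F)$, where $F$ maps the fiber over $u$ to $\widehat X$ and
\[
F^i=F_0^i+\sum_j\sum_{a=1}^{\kappa_i}F^i_{j,a}t_j^a.
\]
We require that for each $j$ the leading coefficients $(F^i_{j,\kappa_i})_i$ represent a point of $X\setminus Y$. A point of $W_0=\{u=0\}$ consists of $r$ teeth with the same value at $0$. Give $u$ weight $1$, $F_0^i$ weight $\kappa_i$, and $F^i_{j,a}$ weight $\kappa_i-a$. This $\Gm$-action contracts $W$ onto a fixed locus contained in $W_0$.

Let $\widehat M\to\overline M_k$ be the $\Gm^\rho$-torsor of tuples of polynomials $G$ representing the associated quasi-map. The formula
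\begin{equation}\label{eq:phi}
F^i=u^{\kappa_i}G^i(t)\Big/\prod_j(t-p_j)^{\kappa_i}
\end{equation}
defines an equivariant map $\phi:\widehat M\times\Gm\to W$. It inserts a base point of fixed order at $t=\infty$. Put $\cK=R\phi_*\jmath_!\Lambda$. By the contraction principle for equivariant complexes (see \cite[Section 6]{Bra03}), applied to $W$ and to $W_0$,
\begin{equation}\label{eq:contract}
H^i(\widehat M\times\Gm,\jmath_!\Lambda)=H^i(W,\cK)=H^i(W_0,\cK).
\end{equation}
For $I\subset\{1,\ldots,r\}$ let $W_0^I\subset W_0$ be the open set where the teeth indexed by $I$ are good.

\begin{lemma}\label{lem:local}
Fix $C_1$, let $\kappa$ be large, and suppose $|I|\geq r-C_1r/b$.
\begin{enumerate}
\item In a neighborhood of $W_0^I$, every point with $u\neq0$ has $r$-free underlying map.
\item We have $H^i(W_0^I,\cK)=0$ for $i<|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:vanish}, assuming Lemma \ref{lem:local}]
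Let $W^+\subset W$ be the closure of the set of points obtained from $M_k^+$ by \eqref{eq:phi}. It contains the support of $\cK$. The teeth that occur in $W^+\cap W_0$ are limits of morphisms.

By (b) and \eqref{eq:moving}, those with $\deg h=\deg\beta-a$ move in dimension at most $\deg\beta+n+\rho-a/2$. If such a tooth is not good, then either $\deg B^i>b$ for some $i$, or $h$ is as in (c). In both cases it moves in dimension at most $\deg\beta+n+\rho-c'b$, for a constant $c'>0$. Let $\Gamma\subset W^+\cap W_0$ be the closed set where more than $C_1r/b$ teeth are not good. Then
\[
\dim\Gamma\leq r(\deg\beta+n+\rho-c'C_1),\qquad\text{while}\qquad D_k\geq r\deg\beta-r.
\]
Choose $C_1$ with $c'C_1\geq n+\rho+\deg z+3$.

(1) Take an irreducible family of dimension at least $D_k-r$ whose images are not in $Y$. We may choose the $p_j$ so that its general member lies in $M_k^+$. The closure of its image in $W$ is $\Gm$-stable, so it meets $W_0$. The intersection has dimension at least $D_k-r>\dim\Gamma$. It therefore meets some $W_0^I$ as in Lemma \ref{lem:local}, and the general member is $r$-free.

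(2) Define $\cK'$ in the same way as $\cK$, using only maps with at most $r$ bubbles. The local cohomology of $\jmath_!\Lambda$ along the stratum with $a$ bubbles lies in degrees at least $a$. So the fiber of $\cK\to\cK'$ lies in degrees greater than $r$.

On the locus with at most $r$ bubbles the fibers of $\phi$ have dimension at most $r\deg z$. Hence $\cK'$ lies in perverse degrees at least $D_k-r\deg z$. Restriction to $u=0$ lowers this bound by at most $1$. It follows that $H^i_\Gamma(W_0,\cK')=0$ for $i<D_k-r\deg z-1-\dim\Gamma$. Thus $H^i_\Gamma(W_0,\cK)=0$ for $i<r$.

The rest of the support is covered by the sets $W_0^I$ of Lemma \ref{lem:local}, and $W_0^I\cap W_0^{I'}=W_0^{I\cup I'}$. For large $\kappa$ we have $|I|\geq r/2$. By Mayer--Vietoris the groups \eqref{eq:contract} vanish for $i<r/2$. Finally, the lowest non-zero group $H^i(\overline M_k,\jmath_!\Lambda)$ injects into the cohomology of a torus torsor over $\overline M_k$.
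\end{proof}

\subsection{The local structure}

\begin{proof}[Proof of Lemma \ref{lem:local}]
\textbf{Step 1: contracting the other teeth.} Let $\mathcal C^\flat$ be the family of curves with ring $R^\flat=\Bbbk[u,t_j:j\in I]$. We compactify it by adding the sections $p_j$ for $j\in I$. Put
\[
a_i=\Bigl\lfloor\frac{\kappa_i(r-|I|)}{|I|}\Bigr\rfloor+1=O(\sqrt\kappa),\qquad s_i=u^{a_i}\frac{\prod_{j\notin I}(t-p_j)^{\kappa_i}}{\prod_{j\in I}(t-p_j)^{a_i}},\qquad s=\prod_is_i.
\]
Partial fractions show that $s_i\in R^\flat$. At $u=0$ it restricts to a non-zero multiple of $t_j^{a_i}$ on each axis, so $R^\flat/s_i$ is finite and free over $\Bbbk[u]$. For $u\neq0$ its zeros are $\infty$ and the $p_j$ with $j\notin I$.

The functions $s_it_j^a$ with $j\notin I$ and $a\leq\kappa_i$ also lie in $R^\flat$. So $F^\flat=(s_iF^i)$ is a quasi-map on $\mathcal C^\flat$. Let $W^\flat$ be the scheme of quasi-maps of this multidegree on the fibers of $\mathcal C^\flat$, with our open condition at the $p_j$ for $j\in I$.

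The $t_j^a$ with $j\notin I$ and $1\leq a\leq\kappa_i$ span, modulo $R^\flat$, an $R^\flat/s_i$-module $\Pi_i$ that is free over $\Bbbk[u]$. Multiplication by $s_i$ maps $\Pi_i$ to $R^\flat/s_i$. To give $F$ is to give $F^\flat$ together with vectors $c^i$ over $\Pi_i$, its principal parts, such that
\begin{equation}\label{eq:principal}
F^{\flat,i}\equiv s_ic^i\pmod{s_i}.
\end{equation}
Thus $W$ is locally closed in the space of such pairs $(F^\flat,c)$, and is open in it over $u\neq0$. Replacing $W$ by an open subset of this space in which it is closed does not affect $\cK$, and we do so.

At a point of $W_0^I$ we have $H^1\bigl(\mathcal T_{F^\flat}(-\lfloor m'/2\rfloor\sum_{j\in I}p_j)\bigr)=0$, because the teeth are good and $a_1=O(\sqrt\kappa)$. This vanishing persists in a neighborhood, which proves (1).

\textbf{Step 2: local models.} Given finitely many points of $X$, choose general linear coordinates on each factor of the ambient space of $\widehat X$. Split them as $(x,y)$ so that $x$ is \'etale on $\widehat X$ above these points and includes one coordinate $x_0^i$ from each factor. Choose as many general multihomogeneous equations $P$ of $\widehat X$ as there are coordinates $y$, and let $J=\partial P/\partial y$.

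There is a multihomogeneous polynomial $\Delta$, divisible by $\det J\cdot\prod x_0^i$ and non-zero above the given points, that multiplies the ideal of $\widehat X$ into $(P)$. The degree of $\Delta$ is bounded independently of the points and of their number, since $P$ varies in a family of finite type.

Fix a point of $W_0^I$, and let $h_j$ be the maps underlying its teeth. Choose $\Delta$ for the points $h_j(0)$ with $j\in I$, and put $\theta=s\Delta(F^\flat)$. On an \'etale neighborhood, the part $E_c$ of the divisor of $\theta$ that specializes to the origin is finite and flat, and is disjoint from the rest. On each axis $\theta$ vanishes to order $O(\sqrt\kappa)$ at the origin.

Consider the scheme of tuples consisting of $u$, a Cartier divisor $E$ of this degree on the fiber over $u$, functions $x$ on $3E$ and $y$ on $2E$, and $c$ satisfying \eqref{eq:principal}. We require that $s\Delta(x,y)$ generates $\OO(-E)/\OO(-2E)$ and that
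\[
\operatorname{adj}(J)P(x,y)\equiv0\pmod{\det J\cdot\OO(-2E)}.
\]
The last condition is independent of the lifts of $x$ and $y$. By Hensel's lemma it says that every lift of $x$ to the completion along $E$ extends to a unique solution of $P=0$ with the given $y$ on $2E$; compare \cite{Dri02}. Such a solution lies in $\widehat X$, because $\Delta(x,y)$ is not a zero divisor. Let $\cY_c$ be the quotient stack of this scheme by the gauge group $(\OO_{3E}^\times)^\rho$.

We treat in the same way the base points of the teeth in $I$ other than $0$, with a second polynomial $\Delta$ and without $s$ or $c$. We get a divisor $E_t$, of degree $O(\sqrt\kappa)$ on each tooth, and a stack $\cY_t$. Near these points $t_j$ is a coordinate for all $u$, so $\cY_t$ does not involve $u$. All base points of nearby quasi-maps lie on $E_c\sqcup E_t$.

We claim that the resulting map $(\pi_c,\pi_t)$ from our neighborhood to $\cY_c\times\cY_t$ is smooth. By \eqref{eq:principal} it is a base change of the map on $W^\flat$ obtained by omitting $c$, so we consider that map. Take an infinitesimal lifting problem. It has solutions locally on the curve: near $E=E_c+E_t$ by Hensel's lemma, and elsewhere by the smoothness of $X$. The solutions form a torsor under a coherent sheaf $\mathcal V$. The gauge directions give a subsheaf $\OO^\rho\subset\mathcal V$, which has $H^1=0$ as the curve has arithmetic genus $0$. We may change $x$ by any function vanishing on $3E$. So $\mathcal V/\OO^\rho$ contains with finite colength a sum $\bigoplus_{j\in I}h_j^*T_X(-E'_j)$, where $\deg E'_j=O(\sqrt\kappa)$. The $h_j$ are $m'$-free, so $H^1(\mathcal V)=0$ and the claim follows.

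\textbf{Step 3: factorization.} By (1), the freeness condition in the definition of $\overline M_k$ is automatic on our neighborhood. A lift of a family $(u,F)$ through $\phi$ therefore amounts to the condition $u\neq0$ and to two independent modifications of the curve, one over $E_c$ and one over $E_t$. Each resolves the base points by $Z$-bubbles. The conditions at $\infty$ and at the $p_j$ with $j\notin I$ concern only $E_c$.

Each of these two problems depends only on the image of $(u,F)$ in $\cY_c$ or $\cY_t$ respectively. Indeed, let $\theta$ be a local equation of $E$. It lies in the ideal $\mathfrak b_i$ generated by the coordinates of $F^{\flat,i}$. Two quasi-maps with the same image differ, after a gauge transformation, by elements of $\theta\mathfrak b_i$. So a modification that resolves one also resolves the other, and the resolved maps agree over $E$, in particular on the bubbles.

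The two spaces of modifications thus descend to the images of $\pi_c$ and $\pi_t$. Let $\cK_c$ and $\cK_t$ be the direct images of $\jmath_!\Lambda$ from them. Smooth base change and the K\"unneth formula \cite{Del77} show that the natural map
\begin{equation}\label{eq:factor}
\pi_c^*\cK_c\otimes\pi_t^*\cK_t\longrightarrow\cK
\end{equation}
is an isomorphism. The second factor, which we call $\mathcal B$, is the direct image from the space of modifications away from $E_c$. It does not depend on the choices defining $E_t$. Hence \eqref{eq:factor} makes sense wherever $E_c$ is defined.

\textbf{Step 4: cohomology.} Stratify $W_0^I$ by conditions on the orders $o_j$ of the teeth at $0$ and on the points $h_j(0)$, for $j\in I$. We do this so that on each stratum $S$ the $o_j$ are constant and one polynomial $\Delta$ works. Then $E_c$ is defined on an \'etale neighborhood of $S$. There $S$ is open in the preimage of a locally closed substack of $\cY_c$. By \eqref{eq:factor}, the $!$-restriction of $\cK|_{W_0}$ to $S$ has the form $\pi_c^*\mathcal L\otimes\mathcal B$, with $\mathcal L$ in non-negative degrees. It suffices to show that its cohomology vanishes in degrees less than $|I|$.

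Let $\varpi:S\to\mathcal J$ record $c$ and, for each $j\in I$, the lowest-order coefficients of the $j$th tooth and the jet $\sigma_j$ of length $m$ of $h_j$ at $0$. Here $\mathcal J$ is the image. The map $\pi_c|_S$ factors through $\varpi$. To see this, use the gauge transformation that replaces each $x_0^i$ by its lowest-order term on each axis. It is regular because it equals $1$ at the origin of every axis, and it fixes $c$. After this transformation $F^\flat$ on $3E_c$ is determined by the recorded data, since $m/\sqrt\kappa$ is large.

Since $m'\geq m+O(\sqrt\kappa)$, the argument of Step 2 applied to each tooth shows that $(\varpi,\pi_t)$ is smooth. A fiber of $\varpi$ is a product over $j\in I$ of spaces of good teeth. The cohomology of $\mathcal B$ on it is
\[
\bigotimes_{j\in I}H^*\bigl(\cQ(o_j,\sigma_j),\jmath_!\Lambda\bigr).
\]
By Construction \ref{cons:spread}(d) each factor has $H^0=0$. So this product lies in degrees at least $|I|$.

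Write our complex as $\varpi^*\mathcal L'\otimes\mathcal B$. By generic base change \cite{Del77}, its direct image lies in degrees at least $|I|$ over a dense open subset of $\mathcal J$. Since $(\varpi,\pi_t)$ is smooth, its $!$-restriction over the complement has the same form, with $\mathcal L'$ replaced by its own $!$-restriction. That complex is still in non-negative degrees. Noetherian induction completes the proof.
\end{proof}

\section{Main results}

Fix $A\to\F_q$ with $q$ large. Constants may now depend on all of Construction \ref{cons:spread}, but not on $k$, $q$ or the homomorphism. Put $\tau_k=\#R_k/q^{D_k}$.

We use two standard bounds for an affine scheme defined by $O(k)$ equations of bounded degree in $O(k)$ variables. First, by B\'ezout's theorem, any union of its components, or a linear projection of one, has at most $C^kq^{\dim}$ points. Second, by \cite[Theorem 12]{Kat01}, an Artin--Schreier sheaf on it with phase of bounded degree has total compactly supported Betti number at most $C^k$.

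\subsection{The recursion}

For a map $f$ over $\F_q$ and a closed point $x\in\A^1$ with residue field of size $q_x$, put
\[
a_x(f)=\frac{\#Z_{f(x)}(\F_{q_x})}{q_x^{\deg z+1}}.
\]
Define $c_a(f)$ and $g_a(f)$ by
\[
\prod_x\bigl(1-a_x(f)T^{\deg x}\bigr)=\sum_ac_a(f)T^a=(1-T)\sum_ag_a(f)T^a.
\]
Every fiber of $Z$ is geometrically irreducible of dimension $\deg z$. So the Lang--Weil estimate gives $a_x(f)=q_x^{-1}(1+O(q_x^{-1/2}))$, uniformly in $f$. Since $\prod_x(1-T^{\deg x}/q_x)=1-T$, taking logarithms gives
\begin{equation}\label{eq:g}
g_0(f)=1,\qquad|g_a(f)|\leq\eta^a,\qquad\text{where }\eta=O(q^{-1/2}).
\end{equation}

\begin{proposition}\label{prop:rec}
Let $k>k_1$, $r=\lceil k/\kappa\rceil$ and $w=\lfloor r/8\rfloor$. Then
\[
\Bigl|\sum_{a=0}^{2w+1}q^{-D_{k-a}}\sum_{f\in R_{k-a}}c_a(f)\Bigr|\leq C^kq^{-w/2}.
\]
\end{proposition}

\begin{proof}
Let $p_1,\ldots,p_r$ be the geometric points of a closed point $v\in\A^1$ of degree $r$. We use these points to define all the spaces $M_{k-a}\subset M^+_{k-a}$.

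\textbf{Step 1: the strata.} Let $\Delta_a$ parametrize a map in $M_{k-a}$ with $a$ ordered $Z$-bubbles at distinct points of $\A^1\setminus v$, together with a point of $\Gm^a$. Define $\Delta_a^+$ likewise from $M_{k-a}^+$. Stratify $\overline M_k$ by the number of bubbles, and filter the local cohomology of $\jmath_!\Lambda$ along each stratum by its cohomology sheaves. This computes $H^*(\overline M_k,\jmath_!\Lambda)$ from the sign-isotypic parts $H^j(\Delta_a)^{\mathrm{sgn}}$ for the symmetric group, placed in degree $j+a$.

We claim that
\begin{equation}\label{eq:sign}
H^j(\Delta_a)^{\mathrm{sgn}}=0\qquad\text{for }j<(a-1)/2.
\end{equation}
By duality it suffices to prove this for $H_c^{\mathrm{top}-j}$ of the fibers over $M_{k-a}$. Such a fiber is the set of tuples in $V^a$ with distinct images in $\A^1$, where $V$ is smooth with connected fibers over an open subset of $\A^1$. In the sign part of $H_c^*(V^a)$ the top class of $V$ occurs at most once, so there $j\geq a-1$.

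A diagonal stratum with $a_1\leq a-2$ singletons has codimension $c\geq(a-a_1)/2$. Apply the claim inductively to the singletons. By the excision sequence, this stratum contributes only when
\[
j\geq2c+(a_1-1)/2-1\geq(a-1)/2.
\]
This proves \eqref{eq:sign}.

\textbf{Step 2: weights.} As $\Delta_a$ is smooth, $H^j(\Delta_a)$ has weights at least $j$. By \eqref{eq:sign}, weights at most $w$ occur only for $a\leq2w+1$, and in total degree at most $3w+1<r/2$. By Theorem \ref{thm:vanish}(2) they cancel in the alternating sum.

For these $a$ we have $\lceil(k-a)/\kappa\rceil\geq r/2\geq\deg\beta$. So by Theorem \ref{thm:vanish}(1), $\Delta_a^+\setminus\Delta_a$ has dimension less than $\dim\Delta_a-r/2$. Hence every eigenvalue of the virtual Frobenius module
\[
\Xi=\sum_{a\leq2w+1}\sum_j(-1)^{a+j}H^j_c(\Delta_a^+)^{\mathrm{sgn}}(\dim\Delta_a)
\]
has absolute value at most $q^{-w/2}$. Since $a<r$, no divisor of degree $a$ over $\F_q$ contains $v$. The trace formula gives
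\begin{equation}\label{eq:trace}
\operatorname{Tr}(\mathrm{Frob}_q,\Xi)=\sum_{a\leq2w+1}q^{-D_{k-a}}\sum_{f\in M^+_{k-a}(\F_q)}c_a(f).
\end{equation}

\textbf{Step 3: the number of eigenvalues.} Over any finite extension of $\F_q$, the $a$th term of the trace is a normalized count of triples weighted by the M\"obius function of $\pi$. A triple consists of $f$, a monic squarefree polynomial $\pi$ of degree $a$ prime to $v$, and a lift to $Z$ of $f$ modulo $\pi$. As in \cite{SS22}, Pellet's formula writes the M\"obius function as $(-1)^a$ times the quadratic character of the discriminant. Up to the $a$th power of a Gauss sum, this character equals
\[
\sum_{y\bmod\pi}\psi(\operatorname{Tr}y^2),
\]
where $\psi$ is an additive character. Here $\operatorname{Tr}y^2$ is the coefficient of $t^{a-1}$ in the remainder of $y^2\pi'$ modulo $\pi$.

Represent $f$ by a tuple of polynomials, and replace $Z$ by an affine-space bundle with affine total space. Express each congruence by adding its quotient as a variable, and each coprimality condition by a B\'ezout identity. We obtain an exponential sum in $O(k)$ variables with $O(k)$ equations, in which the equations and the phase have bounded degree. The added variables multiply the count by a power of $q$, and the choice of polynomials for $f$ multiplies it by $(q-1)^\rho$.

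By Katz's bound, $\Xi\otimes(\Lambda-\Lambda(1))^{\otimes\rho}$ has at most $C^k$ eigenvalues, counted with multiplicity. They have absolute value at most $q^{-w/2}$. So \eqref{eq:trace} is $O(C^kq^{-w/2})$.

\textbf{Step 4: the condition at $v$.} A member of $R_{k-a}$ outside $M^+_{k-a}(\F_q)$ sends all the $p_j$ into $Y$. By Theorem \ref{thm:vanish}(1) and the smoothness of evaluation on free curves, the maps with this property and with image not in $Y$ form a locus of dimension at most $D_{k-a}-r/2$. It has at most $C^kq^{D_{k-a}-r/2}$ points by B\'ezout's theorem. Since $|c_a(f)|\leq2$, these maps do not affect the estimate.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Put
\[
I_k=\sum_{a=0}^kq^{-D_{k-a}}\sum_{f\in R_{k-a}}g_a(f).
\]
By Construction \ref{cons:spread}(b) and Lang--Weil, the $\tau_j$ with $j\leq k_1$ are bounded independently of $q$, and $\tau_{k_1}=N+O(q^{-1/2})$. Let $B_0\geq N+1$ be such a bound.

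Let $k>k_1$, and suppose that $\tau_j\leq B_0$ for all $j<k$. By \eqref{eq:g} we have $|I_j-\tau_j|\leq2B_0\eta$ for $j\leq k$. For $k_1<j\leq k$, let $w_j$ be the value of $w$ in Proposition \ref{prop:rec}. Since $c_a=g_a-g_{a-1}$, that proposition and \eqref{eq:g} give
\[
|I_j-I_{j-1}|\leq C^jq^{-w_j/2}+4B_0\eta^{2w_j+1}.
\]
We have $w_j\geq\max\{2,j/(16\kappa)\}$. So for large $q$ the sum of these errors over all $j>k_1$ is $O(q^{-1/2})$. Thus $\tau_k=N+O(q^{-1/2})$, with a constant independent of $k$. In particular $\tau_k\leq B_0$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
The non-accumulating cone is open, so it contains a rational class and Theorem \ref{thm:count} applies. Let $X'$ be a proper closed subset of $X_{\F_q(t)}$. It suffices to show that only $o(q^{D_k})$ members of $R_k$ lie in $X'$. Put $r=\lceil k/\kappa\rceil$.

A map fails to be $r$-free exactly when $f^*\Omega_X(r-1)$ has a non-zero section. By the presentation of $T_X$, the pairs consisting of a map and such a section are cut out by equations of bounded degree in $O(k)$ variables. By Theorem \ref{thm:vanish}(1) and B\'ezout's theorem, at most $C^kq^{D_k-r}$ members of $R_k$ are not $r$-free.

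Now let $v$ be a closed point of degree $r$. If $f$ lies in $X'$, there are $O_{X'}(q^{r(n-1)})$ possibilities for $f(v)$. The $r$-free maps with a given value at $v$ form a locus of dimension $D_k-nr$, with at most $C^kq^{D_k-nr}$ points. So in total $O_{X'}(C^kq^{D_k-r})$ members of $R_k$ lie in $X'$. The constant $C$ is independent of $X'$, so it is enough to take $q_0>C^\kappa$.
\end{proof}

\section{Examples}

Recall that for a big and nef divisor $L$ on a smooth projective variety $V$, the Fujita invariant $a(V,L)$ is the least $t$ such that $K_V+tL$ is pseudo-effective. For a singular variety it is computed on a resolution.

\begin{example}\label{ex:gap}
Let $X_0$ be a smooth Fano variety, and write $L$ for pullbacks of $-K_{X_0}$. Suppose that $a(X',L)<1$ for every generically finite cover $X'\to X_0$ of degree at least $2$. In a fixed dimension, only finitely many Fujita invariants of big and nef Cartier divisors exceed $1/2$ (\cite[Theorem 1.3]{HL20}). So there is $c>0$ such that $K_{X'/X_0}-cL$ is pseudo-effective for all these covers.

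Let $X\to X_0$ be a birational morphism from a smooth Fano variety. For a cover $\pi:X'\to X$ of degree at least $2$ and a nef class $\gamma$ we get
\[
K_{X'/X}\cdot\gamma\geq(cL-K_{X/X_0})\cdot\pi_*\gamma.
\]
If $X=X_0$, every interior class is therefore non-accumulating. In general the same is true of the interior classes near the pullback of a complete intersection class on $X_0$. This holds even though $X$ may have accumulating subvarieties, and accumulating covers in other directions, as a cubic surface does.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Let $X$ be a complex hypersurface of degree $d\leq n-1$ in $\PP^{n+1}$ with algebraically independent coefficients. By \cite[Theorem 1.9]{JLR26}, every proper subvariety $V$ has $a(V,-K_X)<1$.

Suppose a cover $X'\to X$ has Fujita invariant $1$. If $K_{X'/X}$ has positive Iitaka dimension, a general fiber of its Iitaka fibration maps onto a proper subvariety with Fujita invariant at least $1$, which is impossible. If the Iitaka dimension is zero, then by \cite{Sen21} every component of the branch divisor of the Stein factorization has Fujita invariant greater than $1$. So there is no branch divisor, and the cover is birational because $X$ is simply connected. Now apply Example \ref{ex:gap} and Theorem \ref{thm:dense}, taking $A_0$ to be generated by the coefficients of $X$.
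\end{proof}

\begin{example}\label{ex:conics}
Suppose $X$ has Picard rank $1$ and is covered by rational curves of anticanonical degree $2$. Their universal family is a generically finite cover of degree at least $2$. Its ramification divisor has degree $0$ on these curves, so every class is accumulating. This happens for general hypersurfaces of index $1$ or $2$. Our argument stops at Lemma \ref{lem:GM}: the multiple covers of conics form families of the expected dimension that are not very free. We obtain no conclusion for these varieties.
\end{example}

\end{document}
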